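\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\vt}{\vartheta}
\newcommand{\bt}{\boldsymbol{\vartheta}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\MS}{\mathcal{MS}ph}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\e}{\varepsilon}

\title{Spherical surfaces with conical points:\\ connectedness of the moduli space in positive genus}
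\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In genus zero, the moduli space of spherical surfaces with conical points of assigned angles can have arbitrarily many connected components. We prove that in every positive genus, with any number of conical points, it is connected for generic angles. The proof rests on a degeneration theorem valid in all genera: every component contains surfaces in which just two conical points collide, or just one loop shrinks.
\end{abstract}

\section{Introduction}

Let $\MS_{g,n}(\bt)$ be the moduli space of surfaces of genus $g$ with a metric of curvature $1$ and $n$ labelled conical points of angles $2\pi\bt=2\pi(\vt_1,\dots,\vt_n)$. Mondello and Panov \cite{MP19} proved that for $g>0$ this space is non-empty whenever Gauss--Bonnet allows it. They also showed that $\MS_{0,m+3}(\bt)$ has at least $3^m$ components for an open set of angles, and left open whether such phenomena occur in higher genus. Our results can be summarized as follows:
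\begin{itemize}
\item[(A)] for $g>0$ and generic $\bt$, the space $\MS_{g,n}(\bt)$ is connected;
\item[(B)] in every genus, each component reaches a degeneration of the simplest possible kind.
\end{itemize}

\subsection{Setting}

Surfaces are compact and oriented. Angles at conical points are measured in turns, so that ``angle $\vt$'' means $2\pi\vt$ radians. We write $\bx$ for the set of conical points of $S$, and $\dot S=S\setminus\bx$. The area of $S$ is $2\pi\chi(\bt)$, where
\[
\chi(\bt)=2-2g+\sum_i(\vt_i-1).
\]
The \emph{systole} $\sys(S)$ is half the length of the shortest geodesic arc or loop with endpoints in $\bx$.

Let $\Sp_{g,n}$ be the moduli space of all spherical surfaces of type $(g,n)$, with the bi-Lipschitz topology. Let $\Theta:\Sp_{g,n}\to\RR^n_{>0}$ be the angle map, so that $\MS_{g,n}(\bt)=\Theta^{-1}(\bt)$.

\begin{definition}[Admissible sets of angles]
A vector $\bt$ is \emph{resonant} if $\sum_{i\in I}\pm\vt_i\in\ZZ$ for some non-empty $I$ and some choice of signs. An \emph{admissible set} is a non-empty convex open set $U\subset\RR^n_{>0}$ of non-resonant vectors on which $\chi>0$.
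\end{definition}

Two operations produce a spherical surface from a simpler one, called the \emph{base}. A \emph{splitting} replaces a conical point $p$ by two nearby points $y,z$. A \emph{joining} opens two conical points $p,p'$ of a possibly disconnected base into short geodesic loops and glues the loops, creating one conical point $y$. The angles satisfy, respectively,
\begin{equation}\label{eq:ops}
\vt_y+\vt_z=\vt_p+1+2k,\qquad\qquad \vt_y=\vt_p+\vt_{p'}+1+2k
\end{equation}
up to an arbitrarily small error, where $k\ge0$ is an integer. Precise definitions are in Section \ref{sec:flat}.

\subsection{Main results}

\begin{mainthm}[Connectedness in positive genus]\label{A}
Let $g,n\geq1$.
\begin{itemize}
\item[(a)] For every admissible set $U$, the space $\Theta^{-1}(U)\subset\Sp_{g,n}$ is connected.
\item[(b)] There is a closed subanalytic set $Z\subset\RR^n_{>0}$ of dimension less than $n$ such that $\MS_{g,n}(\bt)$ is connected for every $\bt\notin Z$ with $\chi(\bt)>0$.
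\end{itemize}
\end{mainthm}

There is no restriction on the size of the angles or of the area. For $\bt$ as in (b), the image of the forgetful map to $\mathcal M_{g,n}$ is connected too. So both conclusions of \cite[Theorem B]{MP19}, as phenomena occurring on open sets of angles, are confined to genus zero.

\begin{remark}
Some exceptional set is needed, since $\MS_{1,1}(\vt)$ is disconnected for large odd integers $\vt$ \cite{EMP}. Our set $Z$ comes from Hardt's triviality theorem and is not explicit. We do not prove that it can be taken to be the set of resonant vectors.
\end{remark}

\begin{mainthm}[Elementary degenerations]\label{B}
Let $g\ge0$ and $n\geq1$ with $3g-3+n>0$, and let $U$ be admissible. Every component of $\Theta^{-1}(U)$ contains surfaces obtained by one splitting or one joining from a base with non-integral angles.
\end{mainthm}

\subsection{Context and known results}

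The number of components is one of the basic questions on these spaces listed by Eremenko \cite{Er22}. In genus zero, connectedness is known for three conical points \cite{Er04}, for angles less than one \cite{LT}, and for integral angles \cite{LO}. In positive genus, Eremenko, Mondello and Panov \cite{EMP} described $\MS_{1,1}(\vt)$ and proved that it is connected when $\vt$ is not an odd integer. That theorem starts our induction.

Much more is known about the forgetful map. It is proper for non-resonant angles \cite{MP19}, its degree was computed by Chen and Lin \cite{CL}, and Tan \cite{Tan} recently proved that its fibres are finite. These results do not control components that are mapped with degree zero.

\subsection{Ideas of the proofs}

Moving to the boundary of each component and arguing by induction is the strategy of Kontsevich and Zorich \cite{KZ} for strata of abelian differentials. Here there is no $\mathrm{GL}_2(\RR)$-action to lead us to a convenient boundary point.

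We first observe that (a) implies (b), so that all our surgeries need to preserve the angles only approximately. To prove Theorem \ref{B}, we take a degenerating sequence whose collapsing part is as simple as possible. After rescaling, this part becomes a flat surface with ends and poles, on which twisted periods are coordinates, as in Veech \cite{Ve}. A minimum principle for the periods then shows that it is a pair of pants. Gendron \cite{Ge} used a principle of this kind to exclude complete curves in strata.

To prove Theorem \ref{A}, we change the order of two successive operations by moving along a plane curve that parametrizes flat spheres with four special points. The genus enters because a handle can absorb or release angle.

\subsection{Content of the paper}

Section \ref{sec:prelim} collects preliminaries and deduces (b) from (a). Section \ref{sec:flat} describes the gluing of flat pieces. Theorem \ref{B} is proved in Section \ref{sec:deg}, and Theorem \ref{A}(a) in Section \ref{sec:conn}.

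\section{Preliminaries on spherical surfaces}\label{sec:prelim}

\subsection{Deformations and compactness}

We use the Ehresmann--Thurston principle \cite{Go88,Luo} in the following form. Consider a projective structure with conical points on a compact surface, possibly with boundary. Every small deformation of its monodromy, in which the loops about the conical points still give rotations, is realized by a nearby structure. This structure is unique up to isotopy and to moving the boundary. At a point of integral angle one must also prescribe the centre of the rotation.

Suppose that $S$ has no integral angle. If $(g,n)=(0,2)$, then $S$ is a \emph{football}, with two equal angles \cite{Tr}. If $\chi(\dot S)<0$, the monodromy is not coaxial. Otherwise, for a suitable developing map $f$, the form $df/f$ would be single-valued, with poles at $\bx$ and no zeros, forcing $2g-2\le -n$. Hence $\Sp_{g,n}$ is an orbifold near $S$, and $\Theta$ is a submersion at $S$.

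\begin{lemma}[No compact components]\label{noncompact}
If $d=3g-3+n>0$ and $\bt$ is non-resonant, then $\inf\sys=0$ on each component of $\MS_{g,n}(\bt)$.
\end{lemma}

\begin{proof}
The sets $\{\sys\ge s\}$ are compact \cite[Section 6]{MP19}, so we must exclude a compact component $C$. Let $\mathcal P$ be the moduli space of projective structures with regular singularities of exponent differences $\bt$. It is an affine bundle over $\mathcal M_{g,n}$, and all its monodromies are irreducible by non-resonance. Goldman's form \cite{Go84} therefore pulls back to a closed $2$-form $\Omega$ on $\mathcal P$.

The monodromy identifies $C$ locally with the relative $\mathrm{SO}_3$ character variety. So $\Omega$ is non-degenerate on $C$, and $\int_C\Omega^d\ne0$. But $H^{2d}(\mathcal P;\CC)=H^{2d}(\mathcal M_{g,n};\CC)=0$, because $\mathcal M_{g,n}$ is a connected non-compact orbifold of real dimension $2d$.
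\end{proof}

\subsection{Delaunay pieces}

Let $V$ be the distance from $\bx$. The \emph{Voronoi graph} consists of the points joined to $\bx$ by more than one shortest path. When $\chi(\dot S)<0$, it is a ribbon graph with $n$ faces and with vertices of valence at least three, and $V<\pi$ \cite[Section 4]{MP19}.

\begin{lemma}[Decomposition]\label{pieces}
Let $\chi(\dot S)<0$. A dense set of surfaces with non-integral angles can be cut, along geodesic arcs of length less than $\pi$ with endpoints in $\bx$, into convex triangles and complements in $\Sph$ of convex polygons. The polygon may be a segment, and we then call the piece a \emph{slit sphere}. The arcs include those realizing the systole, and their number is bounded in terms of $g$, $n$ and the area.
\end{lemma}

\begin{proof}
Suppose that a Voronoi vertex has $V=\pi/2$. Then three developed conical points, the vertices of a triangle in some ideal triangulation, lie on a great circle. This is an analytic condition on the monodromy. It is not identically satisfied, as one sees by building the triangulation from small equilateral triangles. So we may assume that no such vertex exists.

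Each Voronoi vertex with $V<\pi/2$ is the centre of an immersed disk with conical points on its boundary only. We triangulate the convex hull of these points.

Each component of $\{V>\pi/2\}$ has convex geodesic boundary, so it is a convex polygon or a bigon. The hemispheres centred in it fill out the complement of the convex hull of the adjacent conical points. This complement is our piece.

Along a Voronoi edge the two nearest conical points do not change. Each maximal subarc with $V<\pi/2$ connects two of the above pieces, which lie on opposite sides of the chord between these two points. Gluing the pieces along the chords gives a surface mapping to $S$ by a local isometry away from $\bx$. The cell structure is dual to the Voronoi graph, up to parallel arcs and diagonals, so the map has degree one. The bound holds because each complement has area at least $2\pi$.
\end{proof}

\subsection{From approximate to exact angles}

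\begin{proof}[Proof that Theorem \ref{A}(a) implies Theorem \ref{A}(b)]
Fix a bound for the angles. The Voronoi graph, together with the shortest segments from its vertices to $\bx$, cuts a surface into triangles. For each of the finitely many trivalent ribbon graphs $\Gamma$ with $n$ faces, let $X_\Gamma$ be the set of all sides and angles of these triangles, allowing edges of length zero.

The set $X_\Gamma$ is given by trigonometric equations and inequalities in bounded variables, so it is definable in $\RR_{\rm an}$. So is the set $X_{\Gamma,\Gamma'}$ of pairs of data describing the same surface, since such data are those that agree after contracting the edges of length zero. The maps $X_\Gamma\to\Sp_{g,n}$ are continuous and proper over the given range of angles, and their images cover it.

By Hardt's theorem \cite[Chapter 9]{vdD}, the angle maps of all these sets are locally trivial off a definable set of dimension less than $n$. Let $\bt$ be non-resonant and outside the closure of this set, and let $U$ be a small ball about $\bt$.

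The images of the components of the $X_\Gamma$ over $U$ form a finite cover of $\Theta^{-1}(U)$ by closed connected sets. Their intersections are recorded by the components of the $X_{\Gamma,\Gamma'}$ over $U$. The same holds over the point $\bt$, with the same intersection pattern. Hence $\Theta^{-1}(\bt)$ is connected if $\Theta^{-1}(U)$ is. Letting the bound grow gives the set $Z$.
\end{proof}

\section{Flat surfaces and gluing}\label{sec:flat}

In this section we describe the flat pieces that appear when a spherical surface degenerates, and how they are glued back.

\subsection{Gluing}

A \emph{flat surface} $F$ is a compact Riemann surface, possibly disconnected, with a metric $|\omega|^2$. Here $\omega$ is a multivalued $1$-form with unitary multipliers. It is holomorphic and non-zero, except at finitely many points where it is $z^{\beta-1}dz$ times a unit. These points are of three kinds:
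\begin{itemize}
\item \emph{sources}, which are conical points of angle $\beta>0$;
\item \emph{ends} of angle $a=-\beta\geq0$;
\item unlabelled \emph{poles}, where $\beta=-1$ and the residue is zero.
\end{itemize}
Sources and ends are called \emph{special points}. A primitive of $\omega$ defines a projective structure which is regular at the poles. On a component of genus $\gamma$ with $k$ poles, summing over the special points gives
\begin{equation}\label{eq:GB}
\sum(\beta-1)=2\gamma-2+2k.
\end{equation}
An end with $a\notin\ZZ$ is isometric near infinity to a cone of angle $a$. At an integral end the monodromy is a translation, which we call the \emph{residue}.

A \emph{pair} $(B,F)$ consists of a possibly disconnected spherical surface $B$ with non-integral angles and a flat surface $F$, whose ends are matched with distinct conical points of $B$ of the same angles. We require each component of $F$ to have an end and a non-integral source, and the result of the matching to be connected. The angles of the pair are those of the sources and of the unmatched points of $B$.

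A sequence of spherical surfaces \emph{converges to} $(B,F)$ if its terms are unions of the following parts:
\begin{itemize}
\item a part converging to $B$ away from the matched points;
\item parts converging, after rescaling, to the components of $F$ away from their ends;
\item annuli without conical points connecting these.
\end{itemize}

\begin{lemma}[Gluing]\label{glue}
Let $U$ be a neighbourhood of the angle vector of $(B,F)$. There are sequences converging to $(B,F)$, and they all lie eventually in one component $[B,F]$ of $\Theta^{-1}(U)$. This component is locally constant in the pair.
\end{lemma}

\begin{proof}
Truncate a component of $F$ along round circles in its ends. The fundamental group of the result, punctured at the sources, is free. We may take as generators the handle loops and all peripheral loops except one about a non-integral source.

In a stereographic chart, the isometry group of the sphere of curvature $\epsilon^2$ tends to the Euclidean group as $\epsilon\to0$. Deform the generators into this group, with prescribed rotation angles at the ends. By Ehresmann--Thurston we get metrics of curvature $\epsilon^2$ with round boundary. The nearby such metrics form a connected family, parametrized by $\epsilon$ and the generators. Rescale to curvature $1$, and glue to $B$ minus small round disks, with arbitrary twists.

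Conversely, take a sequence converging to $(B,F)$. Each connecting annulus contains a round circle near $F$, because its monodromy is a non-trivial rotation. Following the radii outward shows that the annulus is part of a spherical cone. So the sequence arises from the construction above, with bases tending to $B$. As the bases near $B$ form a connected set, both remaining claims follow.
\end{proof}

Suppose that $B$ is itself close to a pair $(B',F')$. Then the lemma gives $[B,F]=[B',F'']$, where $F''$ is obtained from $F\sqcup F'$ by gluing, along round circles, those ends of $F$ that are matched with sources of $F'$. In particular, operations performed at different points commute.

\subsection{Spheres with three or four special points}

\begin{lemma}[Flat pants]\label{pants}
Let $\beta_1+\beta_2+\beta_3=1+2k$ with $k\in\ZZ_{\ge0}$, $\beta_3\notin\ZZ$, and $\beta_1,\beta_2\notin\{0,1,\dots,k\}$. Up to scale, there is a unique flat sphere with these three exponents and $k$ poles. It depends continuously on the exponents.
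\end{lemma}

\begin{proof}
Write $\omega=z^{\beta_1-1}(z-1)^{\beta_2-1}P^{-2}dz$, where $\deg P=k$. The residues at the roots of $P$ vanish exactly when $P$ is an eigenfunction of
\[
L=z(z-1)\partial^2-\big((\beta_1-1)(z-1)+(\beta_2-1)z\big)\partial .
\]
This operator is triangular on polynomials, with distinct eigenvalues $d(d+1-\beta_1-\beta_2)$. So $P$ exists and is unique. The exponents of the equation at $0$ are $0$ and $\beta_1$, so $P(0)\ne0$. Likewise $P(1)\ne0$, and the roots of $P$ are simple.
\end{proof}

We can now define the two operations precisely. A \emph{splitting} is the gluing of flat pants with two sources and one end. A \emph{joining} is the gluing of flat pants with one source and two ends. The integer $k$ in \eqref{eq:ops} is the number of poles. A joining is \emph{separating} if its base is disconnected.

\begin{lemma}[Four special points]\label{four}
Let $\beta_1+\dots+\beta_4=2+2k$ with $k\in\ZZ_{\ge0}$, and suppose that no $\beta_i$ and no $\beta_i+\beta_j$ with $i\ne j$ is an integer. The flat spheres with these exponents form a connected family. For every partition $\{i,j\}\sqcup\{l,m\}$, the family contains a surface glued along a round circle from pants containing $i,j$ and no poles, and pants containing $l,m$. If $\beta_i+\beta_j>1$, the former is glued into a source of the latter; otherwise the roles are reversed.
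\end{lemma}

\begin{proof}
Put the points at $z_1=0$, $z_2=1$, $z_3=t$ and $\infty$. Let $\omega=\prod_{j\le3}(z-z_j)^{\beta_j-1}P^{-2}dz$ and $A=z(z-1)(z-t)$. The residues vanish exactly when $P$ is an eigenfunction of
\[
L_t=A\,\partial^2-A\sum_{j\le3}\frac{\beta_j-1}{z-z_j}\,\partial-\mu z,
\]
where the constant $\mu$ is chosen so that $L_t$ preserves the polynomials of degree at most $k$. This is the Heine--Stieltjes problem. As the exponents are not integers, for $t\ne0,1$ an eigenpolynomial has degree exactly $k$ and does not vanish at any $z_j$. Hence it has simple roots and is determined by its eigenvalue.

The operator $L_t$ is affine in $t$. So our family is the projective plane curve $\det(L_t-\lambda)=0$, of degree $k+1$, minus the three lines $t=0,1,\infty$.

As $t\to\infty$, the operator $-L_t/t$ tends to the operator $L$ of Lemma \ref{pants}, whose eigenvalues are distinct. The operators $L_0$ and $L_1$ are likewise triangular with distinct eigenvalues. Thus the curve is smooth along the three lines. Any two of its irreducible components meet, by B\'ezout's theorem, and they do so off these lines. This proves connectedness.

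On the branch at $t=\infty$ where $P$ tends to a constant, the surface converges on bounded sets to pants without poles, with third exponent $1-\beta_1-\beta_2$. Cutting along a large round circle gives the required decomposition. The other partitions follow by relabelling.
\end{proof}

Two successive operations that share exactly one neck form a flat sphere with four special points. By Lemmas \ref{glue} and \ref{four}, we may regroup these points in any way. We call this an \emph{exchange}. After an exchange, any two points with $\beta_i+\beta_j>1$ can be made to lie in the last operation, and this operation has no poles. The inequality is automatic if the other two points are ends.

We also need the spherical surfaces of type $(0,3)$, which we call \emph{triangular}. For non-integral angles, such a surface exists exactly when
\begin{equation}\label{eq:tri}
\big(\cos\pi(\vt_1+\vt_2)+\cos\pi\vt_3\big)\big(\cos\pi(\vt_1-\vt_2)+\cos\pi\vt_3\big)<0,
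\end{equation}
and it is then unique \cite{Er04}. The components of this region avoid integral angles, and are bounded by planes $\pm\vt_1\pm\vt_2\pm\vt_3=2k+1$ with $k\ge0$.

\begin{lemma}[Degenerate triangular surfaces]\label{tri}
Near a generic point of such a plane, the triangular surface has the following form.
\begin{itemize}
\item With one plus sign, it is a joining of two footballs, creating the point with the plus sign.
\item With two plus signs, it is obtained from a football by a splitting, creating these two points.
\item With three plus signs, it converges after rescaling to flat pants with three sources.
\end{itemize}
\end{lemma}

\begin{proof}
The proof of Lemma \ref{glue} produces surfaces of these forms, with angles tending to the given point. Near that point the region \eqref{eq:tri} is connected, and surfaces are determined by their angles.
\end{proof}

\subsection{Short loops}\label{sec:loops}

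A joining can be described explicitly. Let $a=N+\e>0$, with $N\in\ZZ$ and $0<|\e|\le1/2$, and let $\ell$ be small compared with $r|\sin\pi a|$.

In a disk of radius $r$, take a sector of $2\pi|\e|$ radians and a chord of length $\ell$ cutting off an isosceles triangle at the centre. Let $X$ be the part of the sector beyond the chord. If $\e>0$, glue the two radial sides of $X$ through $N$ copies of the disk, each slit along such a side. If $\e<0$, use instead the complement of $X$ in the disk, and $N-1$ copies.

The result is a \emph{collar}. One of its boundaries is that of the standard disk of angle $a$ and radius $r$. The other is a geodesic loop of length $\ell$, whose corner tends to $\pi+2\pi a$ radians as $\ell\to0$. To \emph{open} a conical point is to replace its standard disk by a collar. Opening two points with the same $\ell$, and gluing the loops through $k$ slit spheres, gives surfaces that converge to a joining as $\ell\to0$.

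\section{Elementary degenerations}\label{sec:deg}

The goal of this section is to prove Theorem \ref{B}. Fix a component $\Cc$ of $\Theta^{-1}(U)$. A \emph{degenerating sequence} is a sequence $(S_k)$ in $\Cc$ whose angles converge to a point of $U$, and for which $s_k=\sys(S_k)\to0$. Such sequences exist by Lemma \ref{noncompact}. We pass to subsequences and make negligible perturbations freely. In particular, we assume that Lemma \ref{pieces} applies, with constant combinatorics.

\subsection{The thin part and the flat limit}

Call an arc of the decomposition \emph{short} if its length is $O(s_k)$. The \emph{thin part} $\Sigma$ is a regular neighbourhood of the union of the short arcs and of the pieces all of whose sides are short. The components of its complement are called \emph{regions}. No region is a disk without conical points, since all arcs in such a disk would be short.

Rescale by $1/s_k$. The pieces contained in $\Sigma$ converge to Euclidean triangles, possibly degenerate, and to complements of convex polygons in the plane. Near $\Sigma$, the other pieces converge to unions of half-strips and sectors.

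We obtain a flat surface $F$, the \emph{flat limit}. Its sources are the points of $\bx\cap\Sigma$, and its ends correspond to the components of $\partial\Sigma$. By \eqref{eq:GB} and non-resonance, every component of $F$ has a non-integral end.

Let $\CC_\chi$ be the local system given by the linear holonomy of $F$. As the sources are non-integral, we have
\[
H:=H^1(\Sigma\setminus\bx;\CC_\chi)\cong H^1(\Sigma,\bx;\CC_\chi),\qquad c:=\dim_\CC H=-\chi(\Sigma\setminus\bx)\geq1.
\]
The form $\omega$ defines a class $z\in H$. The period $z_e$ of an arc $e$ and the residue $\res_j$ at an integral end $j$ are linear functions on $H$. The residues can be prescribed independently, because each component has a non-integral source.

The monodromies of $S_k$ converge in the marking given by the decomposition. The \emph{marked points} of a region $R$ are its ends and the conical points it contains. Each marked point $j$ has a limiting developed position $P_j\in\Sph\subset\RR^3=\mathfrak{so}_3$. We regard a residue at $j$ as the infinitesimal rotation in $P_j^\perp$ that induces it, and we put $\res_j=0$ at non-integral marked points.

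\begin{lemma}[Deforming the flat limit]\label{deform}
Let $v\in H$, and let $\sigma_j\in\RR$ be numbers attached to the marked points. Suppose that
\begin{equation}\label{eq:obs}
\sum_{j\in R}\big\langle m,\ \res_j(v)+\sigma_jP_j\big\rangle=0
\end{equation}
for every region $R$ and every vector $m$ fixed by the limiting monodromy of $R$. If $v$ and $\sigma$ are small, there is a degenerating sequence with the same thin part and limiting monodromy, whose flat limit is a small deformation of $F$ with class $z+v$. The monodromy at an integral end $j$ is changed by $s_k(\res_j(v)+\sigma_jP_j)+o(s_k)$.
\end{lemma}

\begin{proof}
On a component of $\Sigma$, the limiting monodromy consists of rotations about one point $P$. So the adjoint local system splits as $\RR P\oplus\CC_\chi$. Add to $v$ a class with values in $\RR P$ that takes the value $\sigma_j$ at each end. This is possible because the loop about a source can absorb the sum.

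By Poincar\'e duality, \eqref{eq:obs} is exactly the condition for the boundary values $\res_j(v)+\sigma_jP_j$ to extend over $R$. By Mayer--Vietoris, all these classes come from a class $\xi\in H^1(\dot S;\mathfrak{so}_3)$, which we may take linear in $(v,\sigma)$.

Cut $S_k$ into disks along arcs dual to the Voronoi edges, each made of two length-minimizing segments. Represent $\xi$ by a cochain, and multiply the gluing rotations along these arcs by $\exp(s_k\xi)$.

Outside disks of radius a small fixed multiple of $s_k$ about $\bx$, the injectivity radius is bounded below by a multiple of $s_k$. A ball of this radius meets the minimizing segments a bounded number of times. Averaging the modified developing maps at scale $s_k$ therefore gives an equivariant map whose differential has changed by $O(|\xi|)$. This map is an immersion if $\xi$ is small.

At a conical point the angle is not an integer. So the axis of the monodromy moves by $O(s_k|\xi|)$, and we can fill in a standard cone. Using $t\xi$ with $0\le t\le1$ gives a path from $S_k$, along which the angles change by $O(s_k)$. After rescaling, only the $\CC_\chi$-component of $\xi$ affects the flat limit.
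\end{proof}

Let $M_R$ be the space of vectors that are fixed by the limiting monodromy of $R$ and are orthogonal to all the $P_j$ with $j\in R$. If $M_R\ne0$, all marked points of $R$ are integral ends. By linear algebra, \eqref{eq:obs} can be solved for $\sigma$ exactly when $v$ lies in the real subspace
\[
W=\Big\{v\in H:\ \sum_{j\in R}\langle m,\res_j(v)\rangle=0\ \text{ for all $R$ and all }m\in M_R\Big\}.
\]
Let $n_R$ be the number of integral ends of $R$, and set $N(v)=\sum_j|\res_j(v)|^2$. Then
\begin{equation}\label{eq:rank}
\operatorname{rank}_\RR N|_W=\sum_R\big(2n_R-\dim M_R\big),
\end{equation}
and all terms of the sum are non-negative.

\subsection{Reduction to one scale}

\begin{lemma}[One scale]\label{onescale}
Every degenerating sequence can be replaced by one with the same thin part and the following properties.
\begin{itemize}
\item[(i)] The monodromy of each region differs from its limit by $O(s_k)$.
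\item[(ii)] Each region $R$ converges to a closed spherical surface $B_R$ with conical points at its marked points, or else $R$ is an annulus with two ends of angle $0$ which converges to a segment of length in $(0,\pi)$.
\end{itemize}
\end{lemma}

\begin{proof}
For each piece $\Sph\setminus Q$ other than a slit sphere, triangulate the convex polygon $Q$ by the diagonals from one vertex. Let $\ell^k$ be the vector of lengths of all arcs and diagonals. It lies in the convex polytope $\Pi$ on which all lengths are in $(0,\pi)$, and every triangle with sides $a,b,c$ has positive \emph{slacks}
\[
\tau_a=\tfrac12(b+c-a),\quad \tau_b,\quad \tau_c,\quad \tau_0=\pi-\tfrac12(a+b+c).
\]
A point of $\Pi$ defines a spherical surface provided that, in each $Q$, the angle at the chosen vertex is less than $2\pi$ radians. Indeed, $Q$ is then star-shaped and embedded.

Let $K$ be the set of arcs and diagonals whose length is within $O(s_k)$ of $0$ or $\pi$. If two sides of a triangle lie in $K$, so does the third. Let $\Pi_K$ be the face of $\overline\Pi$ on which these lengths equal their limits. It contains the point at which all other lengths are $\pi/2$.

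By Hoffman's error bound \cite{Ho}, the distance from $\ell^k$ to $\Pi_K$ is $O(s_k)$. So we can choose $\ell^*\in\Pi_K$ at distance $O(s_k)$ from $\ell^k$, such that all triangles without a side in $K$ are non-degenerate at $\ell^*$. Put $\ell(t)=t\ell^k+(1-t)\ell^*\in\Pi$ for $0<t\le1$.

We claim that along this segment the angles of all triangles change by $o(1)$ as $k\to\infty$.

For a triangle without a side in $K$, the derivatives of $\cos A$ with respect to the sides are at most $2/\min(\sin a,\sin b,\sin c)$. This is $o(1/s_k)$, which proves the claim in this case.

For the other triangles we use the formula
\[
\tan^2\frac A2=\frac{\sin\tau_b\,\sin\tau_c}{\sin\tau_a\,\sin\tau_0}.
\]
Either two or four of these sines are $O(s_k)$, and along the segment they are multiplied by $t(1+o(1))$. The others are much larger than $s_k$, and are multiplied by $1+o(1)$. So either the quotient is multiplied by $1+o(1)$, or $A$ stays $o(1)$-close to $0$ or $\pi$. This proves the claim.

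Now fix a large $k$. The surfaces defined by $\ell(t)$ exist and lie in $\Cc$. As $t\to0$, their angles converge to a point of $U$. The formula above shows that the angles of all triangles are analytic at $t=0$, so the monodromy converges at rate $O(t)$.

The formerly short arcs have length proportional to $t$, and the other arcs have positive limits. Each triangle is non-degenerate in the limit, or after rescaling near its short sides, and the polygons $Q$ remain nearly convex. So no new short arc appears, the systole is comparable to $t$, and the thin part is unchanged.

The only pieces of a region that collapse are the convex triangles with one short side and two sides tending to a length in $(0,\pi)$. If an end meets only such triangles, they form an annulus, and we are in the second case of (ii). Otherwise all ends of the region have positive angle, and we are in the first case.
\end{proof}

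For such a sequence there is a second kind of deformation. Let $j$ be an integral end of positive angle. Suppose that its monodromy is $E_k=\exp(s_ku+o(s_k))$ with $u\ne0$, and take a fixed small annulus about $j$ in $B_R$. Across this annulus, compose the developing map with rotations about the axis of $E_k$, through an angle that varies from $0$ to a small fixed value.

These rotations commute with $E_k$, so the result is a spherical surface with the same angles. We call this a \emph{twist}. It preserves (i), (ii), the flat limit, and the monodromy of each region. Its only effect on the limiting data is to rotate $P_j$ about $u$, relative to the rest of $R$.

\subsection{A minimal thin part is a pair of pants}

Let $\kappa(\Sigma)$ be the maximal number of disjoint, pairwise non-homotopic, essential arcs in $\Sigma$ with endpoints in $\bx$. It decreases strictly when $\Sigma$ is replaced by a smaller subsurface filled by such arcs.

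\begin{proposition}[Minimal thin parts]\label{minimal}
If a degenerating sequence minimizes $\kappa(\Sigma)$, then $c=1$. In other words, its flat limit is a flat pair of pants.
\end{proposition}

\begin{proof}
Assume that the sequence is as in Lemma \ref{onescale}.

\emph{Step 1: we can arrange that either $W=H$ or $N|_W$ has rank at least $3$.}
By \eqref{eq:rank}, we need only consider regions with $M_R\ne0$ and $2n_R-\dim M_R\le2$. The annuli of Lemma \ref{onescale}(ii) have $n_R=2$ and $\dim M_R=1$, so they are not among these.

If $\dim M_R=2$, the monodromy of $R$ is trivial. Then $B_R$ is a branched cover of $\Sph$, which cannot have just one marked point because $R$ is not a disk. Two cases remain.

In the first case $n_R=1$ and $M_R=\RR m$. Lemma \ref{deform} allows us to add to $u$ a small multiple of $m\times P_j$, so we may assume that $u$ is parallel to neither $P_j$ nor $m$. A twist then moves $P_j$ off $m^\perp$, making $M_R=0$.

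In the second case $n_R=2$, $\dim M_R=2$ and $P_2=\pm P_1$. We may add to $u$ any small vector in $P_1^\perp$, with the opposite residue at the other end. So we may assume that $u$ is not parallel to $P_1$. A twist then makes $P_1$ and $P_2$ independent, and $R$ contributes $3$ to \eqref{eq:rank}.

\emph{Step 2: a compact family.}
Consider all flat limits obtained from ours by finitely many applications of Lemma \ref{deform}, normalized to have systole $1$. Given a sequence $(F_i)$ of them, choose $S'_i\in\Cc$ approximating $F_i$ so closely that $(S'_i)$ is a degenerating sequence, with the same limiting angles and the same limits of the regions.

The thin part of $(S'_i)$ is contained in the subsurface that approximates $F_i$. By minimality of $\kappa$ it is isotopic to that subsurface. Hence a subsequence of $(F_i)$ converges to the flat limit of $(S'_i)$.

The closure $\Fc$ of our family is therefore compact. Each of its points is a flat limit, with the same spaces $M_R$. Lemma \ref{deform} thus applies at every point of $\Fc$, and the resulting surfaces belong to $\Fc$ up to scale.

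\emph{Step 3: the rank cannot be at least $3$.}
Suppose that it is. Then $N$ does not vanish identically on $\Fc$. Choose $F\in\Fc$ minimizing the ratio between the squared length of the shortest saddle connection $e$ and $N(z)$. Call the minimum $\lambda>0$.

Saddle connections persist under small deformations. So $|z_e+v_e|^2-\lambda N(z+v)$ has a local minimum at $v=0$ on $W$. This gives $|v_e|^2\ge\lambda N(v)$ on $W$, so $N|_W$ has rank at most $2$. This is a contradiction, and therefore $W=H$.

\emph{Step 4: the minimum principle.}
Fix a non-integral end. Near infinity it has a coordinate $w$ centred at the apex of its cone. Let $\rho(F)>0$ be the smallest $r$ for which the local isometry from $\{|w|>r\}$ to $F$ meets no source. The function $\rho$ is upper semicontinuous on $\Fc$.

Some source lies on the circle $|w|=\rho(F)$, and its coordinate is a linear function $w_*$ on $H$. The radial ray from this source to infinity persists under small deformations. Hence $\rho\ge|w_*|$ near $F$, with equality at $F$.

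Let $D(F)$ be the least product of the lengths of $c$ saddle connections forming a basis of $H_1(\Sigma,\bx;\RR)$. This function is lower semicontinuous. Indeed, a saddle connection converges to a chain of saddle connections, and the exchange property of bases allows us to keep one link of the chain.

The arcs of a minimal basis do not cross. At a crossing, take the shortest of the four half-arcs. Using it, the other strand is homologous to a sum of two paths, each with a corner and no longer than that strand. The strand is therefore homologous to a sum of strictly shorter saddle connections, and can be exchanged for one of them.

Since the arcs are independent in homology, every complementary component contains a boundary circle of $\Sigma$. Counting Euler characteristics shows that all these components are annuli. So $\Sigma$ retracts onto the arcs, and their periods $z_1,\dots,z_c$ are linear coordinates on $H$.

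Choose $F\in\Fc$ minimizing $D/\rho^{\,c}$, and a minimal basis for it. The holomorphic function $z_1\cdots z_c/w_*^{\,c}$ on $H$ has a non-zero local minimum of its modulus at $z$. It is therefore constant. By unique factorization every $z_i$ is a multiple of $w_*$, and so $c=1$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

Take a minimal sequence as in Lemma \ref{onescale}. By Proposition \ref{minimal}, its flat limit is a pair of pants. If all the ends are non-integral, the sequence converges to a splitting or a joining, and we are done.

Otherwise there is one source, one non-integral end, and one integral end $j$. The short arcs are then parallel copies of a single loop $e$, separated by slit spheres. The residue at $j$ is non-zero, since its modulus is the length of $e$. The region $R$ containing $j$ has only one integral end, so it converges to a surface $B_R$.

We want to solve \eqref{eq:obs} with $v=0$ and $\sigma_j\neq0$. This is possible unless some invariant vector $m$ is orthogonal to all the other marked points of $R$, but not to $P_j$. The other marked points are non-integral, so in that case there are none, and the monodromy of $B_R$ is a non-trivial group of rotations about $m$.

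Suppose that this happens. Then $E_k$ is a product of commutators of elements within $O(s_k)$ of rotations about $m$. So $u\perp m$. Also, $u$ is not parallel to $P_j$, because the residue is non-zero. After a small twist we may assume $P_j\ne\pm m$.

The circle traced by $P_j$ about $u$ contains an arc that joins $P_j$ to the equator $m^\perp$ and avoids $\pm m$. Twisting along this arc moves the branch point of $B_R$ without changing the monodromy. By uniqueness of deformations, it amounts to composing the developing map of $B_R$ with M\"obius transformations fixing $\pm m$. These surfaces form a compact family, so finitely many twists bring $P_j$ to the equator. There \eqref{eq:obs} can be solved as required.

Now apply Lemma \ref{deform} repeatedly with this solution. The limiting data do not change, and $u$ is replaced by $u+TP_j$ with $T$ as large as we like. For large $k$, the monodromy at $j$ is then a non-trivial rotation, whose axis is within $O(1/T)$ of $P_j$.

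On each side of the loops, the neighbourhood of some fixed width is embedded, because the regions converge and the corners exceed $\pi$. This neighbourhood is determined by the length of $e$ and the size of the corner. So, for $T$ and $k$ large, it contains a collar as in Section \ref{sec:loops}, with non-integral angle.

Replacing the two collars by standard disks gives a base $B$. Keeping $B$ fixed and shrinking the loops, we stay in $\Cc$ and converge to a joining. \qed

\section{Connectedness in positive genus}\label{sec:conn}

We prove Theorem \ref{A}(a) by induction on $(g,n)$, in lexicographic order. The spaces concerned are non-empty by \cite[Theorem A]{MP19}.

For $(g,n)=(1,1)$, the fibres of $\Theta$ over $U$ are connected by \cite{EMP}. They are linked by the continuous family of tori $(h_\vt)_{\vt>1}$ constructed in \cite[Section 2]{MP19}. This settles the first case.

Fix a component $\Cc$ of $\Theta^{-1}(U)$. We say that $\Cc$ \emph{has} a splitting or a joining if $\Cc=[B,F]$ for such an operation $F$.

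Flat pants persist when the angles of the base change slightly, and $U$ is open. So we may perturb the base until its angles are generic, subject only to the equality of the two angles of a football. We may then apply Lemma \ref{four}, Theorem \ref{B} and the induction hypothesis to its components, using arbitrarily small admissible sets. We do this without further comment.

One consequence will be used repeatedly. Consider a component of a base that has positive genus and type smaller than $(g,n)$, and two of its points whose angles have sum greater than $1$. Then the component can be deformed to a splitting without poles that creates these two points. Indeed, such a splitting exists by \cite[Theorem A]{MP19}, and the induction hypothesis connects it to the given surface.

\subsection{One conical point}

\begin{proposition}\label{n1}
If $n=1$, then $\Cc$ has a non-separating joining, and $\Theta^{-1}(U)$ is connected.
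\end{proposition}

\begin{proof}
By Theorem \ref{B}, $\Cc$ has a joining of two points $p,p'$. A sphere cannot have just one non-integral conical point. So for $g=1$ the joining is non-separating, and there is nothing more to prove. Let $g\ge2$.

Suppose that the joining is separating. By induction, $p$ can be obtained by a non-separating joining of two points $q,q'$. Exchange so that the last operation involves $q$.

Suppose instead that it is non-separating. Then the base has type $(g-1,2)$, and can be deformed to a splitting that creates $p,p'$. The base of this splitting has a joining, by Theorem \ref{B}. After an exchange, one of the two points, say $p$, is created by a joining. Exchange again so that the last operation involves $p'$.

In both cases we get a non-separating joining without poles. Deform its base to a splitting without poles that creates the two joined points. Then $\Cc=[B_0,F]$, where $B_0$ has type $(g-1,1)$, and $F$ is a flat torus with one source, one end and no poles.

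For given angles, a twice-marked torus carries exactly one such metric up to scale, given by the Green function. So these surfaces $F$ form a connected family. The bases $B_0$ do too, by induction. By Lemma \ref{glue}, $\Cc$ is unique.
\end{proof}

\subsection{All splittings lie in one component}

From now on $n\ge2$. By non-resonance we may assume that $\vt_1<\dots<\vt_n$ on $U$. Gauss--Bonnet gives $\vt_n>1$.

\begin{proposition}\label{unique}
At most one component of $\Theta^{-1}(U)$ has a splitting.
\end{proposition}

\begin{proof}
The splittings without poles that create $x_{n-1},x_n$ form a connected family, by induction. So it suffices to show that a component with a splitting has one of this kind.

If $n=2$, the base has a joining by Theorem \ref{B}, and an exchange gives what we want.

Let $n\ge3$, and suppose that $p$ is split into $x_i,x_j$. Let $l$ be the largest index different from $i$ and $j$. We claim that $\vt_p+\vt_l>1$. This is clear if $\vt_l>1$. Otherwise all the points of the base other than $p$ have angle less than $1$, and the claim follows from Gauss--Bonnet.

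Deform the base to a splitting that creates $p$ and $x_l$. The point $x_n$ is among $x_i,x_j,x_l$, so the two largest of these three angles have sum greater than $1$. An exchange gives a splitting without poles that creates these two points. After at most two such steps, the pair is $x_{n-1},x_n$.
\end{proof}

It remains to prove that every component has a splitting. The following lemma lists the basic ways of finding one.

\begin{lemma}[Finding a splitting]\label{find}
Suppose that $\Cc$ is obtained from a base by joinings of disjoint pairs of points, and let $C$ be a component of the base. Then $\Cc$ has a splitting in each of the following cases.
\begin{itemize}
\item[(a)] $C$ has a splitting that creates two points not joined to each other.
\item[(b)] $C$ is triangular and converges to flat pants with three sources, one of which is joined to a point outside $C$.
\item[(c)] There is only one joining, and $C$ has positive genus and carries a conical point that is not joined.
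\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $y,z$ be the two points. If $y$ is joined to $y'$ to create $x$, an exchange gives a splitting that creates $x,z$. Do the same with $z$ if necessary. The resulting splitting commutes with the remaining joinings.

(b) The flat pants and the joining form a flat sphere with three sources and one end. The three angles have sum greater than $2$, so the two largest have sum greater than $1$. Lemma \ref{four} gives a splitting to which (a) applies.

(c) The type of $C$ is smaller than $(g,n)$, and some angle of $C$ exceeds $1$. So $C$ has two points, at least one of them not joined, whose angles have sum greater than $1$. Deform $C$ to a splitting that creates them, and apply (a).
\end{proof}

By Theorem \ref{B}, we may assume that $\Cc$ has a joining. Suppose that it is separating and that Lemma \ref{find}(c) does not apply. Then one component of the base has genus $g$ and a single conical point. By Proposition \ref{n1} and an exchange, $\Cc$ also has a non-separating joining.

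For $g\ge2$, Lemma \ref{find}(c) applies to every non-separating joining. So \emph{the theorem is proved for $g\geq2$, once it is known in genus one}.

\subsection{Tori}

\begin{proposition}\label{tori}
If $g=1$ and $n\ge2$, then $\Cc$ has a splitting.
\end{proposition}

\begin{proof}
\emph{Step 1: the case $n=2$.}
As we have just seen, we may assume that $\Cc$ has a non-separating joining. Its base is triangular, with angles $a,a',\vt$, where the first two points are joined.

Keep $a+a'$ and $\vt$ fixed. By \eqref{eq:tri}, the difference $a-a'$ ranges over an interval of length less than $2$. Its endpoints $D_\pm$ are such that $o_\pm=D_\pm\pm\vt$ are odd integers. If $o_+\le-1$ and $o_-\ge1$, then $D_--D_+\ge2+2\vt$, which is impossible.

So $o_+>0$ or $o_-<0$. At the corresponding endpoint, Lemma \ref{tri} gives a splitting that creates the third point and one of the joined points. Lemma \ref{find}(a) concludes this case. From now on $n\geq3$.

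\emph{Step 2: separating joinings.}
By Lemma \ref{find}(c), we may assume that the base consists of a torus $T$ with one conical point of angle $a$, and a sphere $C$ whose joined point has angle $a'$.

If $n\ge4$, apply Theorem \ref{B} to $C$.

If $n=3$, then $C$ is triangular. Vary $a'$, with $a+a'$ fixed, until $C$ degenerates as in Lemma \ref{tri}. The range of $a'$ has length less than $1$, so in at least one of the two directions $a$ does not cross an integer. We move in that direction. The torus $T$ can follow, because it can first be connected to $h_a$.

If $C$ has a splitting or becomes flat, use Lemma \ref{find}(a) or (b). If $C$ has a joining, perform it last, using an exchange if it creates the point joined to $T$. We obtain a separating joining whose torus component carries a further conical point, and Lemma \ref{find}(c) applies.

\emph{Step 3: a non-separating joining of two points $p,p'$ created by one splitting.}
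Suppose that the splitting has $k$ poles and is performed at a point $q$ of a base $B_0$. Let $a\le a'$ be the angles at $p,p'$, and let $N=\min(\lfloor a\rfloor,k)$. Decrease $a$ to $N+\e$, with $\e>0$ small and $a+a'$ fixed. The flat pants persist by Lemma \ref{pants}, since $a'>k$, and $a$ either stays greater than $k$ or stays non-integral.

When $a$ or $a'$ crosses an integer, we continue the joining as follows. Cut along a geodesic arc from $p$ to $p'$. Insert two thin isosceles triangles whose legs have the length of this arc, one with its base at $p$ and one with its base at $p'$. Glue the two bases through the required number of slit spheres. This construction is continuous in the angles. When the angles are non-integral, it converges to the joining as the triangles become thin.

Now take an isosceles triangle with apex angle $2\pi\e$ radians and legs of length $t\in(0,\pi)$. Glue its legs through $N$ slit spheres. Its base becomes a loop of length at most $2\pi\e$. Open $q$ into a loop of the same length, and glue the two loops through $k-N$ slit spheres.

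The apex has angle $N+\e$, and the base point of the loop has angle $a'+O(\e)$. As $t\to0$, this surface converges to our splitting, by the uniqueness in Lemma \ref{pants}. As $t\to\pi$, it converges to a joining of $q$ with a football of angle $N+\e$. An exchange that makes $q$ part of the last operation gives a separating joining, and Step 2 applies.

\emph{Step 4: reduction to necklaces.}
A \emph{necklace} of length $r\ge2$ is a cyclic sequence of $r$ spheres, each with two distinguished points, in which consecutive spheres are connected by a joining of distinguished points. The $r$ joinings create distinct conical points, so $r\le n$.

By Step 2 we may assume that $\Cc$ has a non-separating joining of two points $p,p'$. Apply Theorem \ref{B} to its base, which has type $(0,n+1)$.
\begin{itemize}
\item A splitting is covered by Lemma \ref{find}(a) or by Step 3.
\item A joining that creates $p$ or $p'$ gives a separating joining after an exchange.
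\item A joining that creates another point, and does not separate $p$ from $p'$, is separating when performed last.
\item Any other joining gives a necklace of length $2$.
\end{itemize}

So suppose that $\Cc$ has no splitting, and choose in it a necklace of maximal length. The same list shows that no sphere of the necklace can have a splitting or a joining, since we would get a splitting of $\Cc$, a separating joining, or a longer necklace. By Theorem \ref{B}, all the spheres are therefore footballs or triangular. By Lemma \ref{find}(b), no triangular sphere of a necklace in $\Cc$ can become flat.

\emph{Step 5: no football of a necklace has nearly integral angle.}
Suppose that a football has angle $N\pm\e$, with $N\ge0$ an integer and $\e>0$ small. Realize the two adjacent joinings by loops of the same length $\ell$.

Let $Q_d$ be the equiangular spherical quadrilateral with sides $\ell,d,\ell,d$. Its area satisfies
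\[
\sin\big(\mathrm{Area}(Q_d)/4\big)=\tan(\ell/2)\tan(d/2).
\]
In the case $N+\e$, glue the sides of length $d$ of $Q_d$ through $N$ slit spheres. In the case $N-\e$, use $\Sph\setminus Q_d$ and $N-1$ slit spheres. We get an annulus bounded by two loops of length $\ell$, with corners of $\pi+2\pi N\pm\frac12\mathrm{Area}(Q_d)$ radians.

If $\mathrm{Area}(Q_d)=4\pi\e$, this annulus converges to our football as $\ell\to0$. Insert it in place of the football, and decrease $d$ to $\ell$. The angles change by $O(\e)$, so we remain in $\Cc$.

With $d=\ell\to0$, the two joinings merge into a flat sphere with two sources and two ends. By Lemma \ref{four}, $\Cc$ has a splitting. This is a contradiction.

\emph{Step 6: conclusion.}
Suppose first that the maximal necklace has a triangular sphere. Increase the angle at one of its distinguished points. Compensate by alternately decreasing and increasing the angles of the following footballs, and finally the angle at the first distinguished point of the next triangular sphere, which may be the same one. The angles $\bt$ do not change.

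Eventually a football has nearly integral angle, or a triangular sphere degenerates as in Lemma \ref{tri}. These are excluded by Steps 5 and 4 respectively. So all the spheres are footballs, and $r=n$.

If $n$ is even, we can change the angles of the footballs alternately by $\pm t$ without changing $\bt$. One of them becomes nearly integral, which contradicts Step 5.

If $n$ is odd, regard two adjacent footballs and the joining between them as one triangular sphere. Its angles $a,a',\vt$ lie near a plane $\vt-a-a'=2k+1$. We now have a necklace of length $n-1\geq2$.

As $n-1$ is even, the alternating variation changes $a$ and $a'$ by the same amount. Move away from the plane. By Step 5, the variation continues until \eqref{eq:tri} becomes an equality again. This happens at the next zero of $\cos\pi(a+a')+\cos\pi\vt$, where $a+a'+\vt$ is an odd integer. By Lemma \ref{tri} the triangular sphere becomes flat, which Step 4 has excluded.
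\end{proof}

Thus for $g\ge1$ and $n\ge2$ every component of $\Theta^{-1}(U)$ has a splitting. By Proposition \ref{unique} there is only one component. Together with Proposition \ref{n1}, this completes the induction and the proof of Theorem \ref{A}. \qed

\end{document}
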